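\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{propb}{Proposition B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\ddb}{i\partial\overline{\partial}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\MA}{\operatorname{MA}}
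\newcommand{\bary}{\operatorname{bar}}

\begin{document}

\title{Complete Kähler-Ricci shrinkers on spherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which smooth spherical Fano fibrations, compact or not, carry a
complete shrinking Kähler-Ricci soliton invariant under a maximal compact
subgroup. The answer depends only on the position of a weighted barycenter of
the moment polyhedron. Nothing is assumed on the base of the fibration or on the
geometry at infinity. The soliton is a limit of solutions to degenerate
Monge-Ampère equations on a compactification, which we control through a
Legendre transform built from highest weight vectors.
\end{abstract}

\section*{Introduction}

Every toric Fano manifold carries a Kähler-Ricci soliton, by a theorem of
X.-J.~Wang and Zhu \cite{WZ04}. When the torus is replaced with a reductive
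group, an obstruction appears. Delcroix \cite{Del17} showed that a Fano group
compactification is Kähler-Einstein exactly when the Duistermaat-Heckman
barycenter of its polytope lies in $2\rho+\Xi$, where $2\rho$ is the sum of the
positive roots and $\Xi$ is the relatively open cone that they span. This
criterion was later extended to solitons and to all spherical Fano varieties
\cite{Del20,LTZ20,LLW22}.

We remove the compactness assumption from this theory. A \emph{shrinker} is a
complete Kähler metric $\omega$ such that
\[
\Ric(\omega)+\ddb f=\omega
\]
for some function $f$ with holomorphic gradient. Sun and Zhang \cite{SZ24} proved
that the underlying manifold is always a \emph{Fano fibration}: it is projective
over an affine variety and its anticanonical bundle is ample. They conjectured
that K-polystability characterizes the existence of a shrinker.

Let $G$ be a connected complex reductive group with maximal compact subgroup $K$,
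and let $X$ be a smooth Fano fibration which is a spherical $G$-variety. The
anticanonical bundle has a moment polyhedron $P$, unbounded if $X$ is not
compact, with a distinguished interior point $\kappa$ and a Duistermaat-Heckman
polynomial $\Pi$. Let $\cV$ be the valuation cone, let $\cV_0=\cV\cap-\cV$, and
let $\Xi$ be the relative interior of
$\{p~;~\pr{v}{p}\leq0\ \forall v\in\cV\}$. The \emph{Reeb cone} $\cR$ consists of
those $b\in\cV_0$ for which $\pr{b}{\cdot-\kappa}$ is proper and bounded below on
$P$. For $b\in\cR$, we write $\bary_b(P)$ for the barycenter of the measure
$e^{-\pr{b}{\lambda-\kappa}}\Pi(\lambda)d\lambda$ on $P$.

\begin{thma}
A smooth spherical Fano fibration $X$ carries a $K$-invariant shrinker if and
only if there is $b\in\cR$ such that
\[
\bary_b(P)\in\kappa+\Xi.
\]
In that case $b$ generates the soliton vector field, and it is the unique
minimizer on $\cR$ of $b\mapsto\int_Pe^{-\pr{b}{\lambda-\kappa}}\Pi(\lambda)d\lambda$.
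\end{thma}

For a bi-equivariant embedding of a reductive group, $\kappa=2\rho$,
$\Pi(\lambda)=\prod_{\alpha>0}\pr{\alpha}{\lambda}^2$, and $\Xi$ is the cone of
the first paragraph. Since a Kähler-Einstein metric on a Fano manifold can be
taken invariant \cite{Mat57}, the main theorem of \cite{Del17} is the case where
this embedding is compact and $b=0$. If $X$ is horospherical, then $\cV=\cV_0$ and
the minimizer always satisfies the condition. Thus every smooth horospherical
Fano fibration whose polyhedron contains no line carries a shrinker.

Few existence results are available on non-compact manifolds. Besides explicit
metrics such as those of \cite{FIK03}, there is the shrinker of Bamler,
Cifarelli, Conlon and Deruelle on the blow-up of $\PP^1\times\C$ at a point
\cite{BCCD24}. The work closest to ours is that of F.~Wang and Zhu \cite{WZ26}.
They construct shrinkers on toric manifolds and, under a barycenter condition, on
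group embeddings, provided that the polyhedron is \emph{parabolic}, that is,
unbounded in a single direction. They conjecture that this restriction is
unnecessary (see their introduction and Conjecture~8.4). Theorem~A lifts the
restriction, identifies the exact condition on the polyhedron, and covers all
spherical manifolds. A result of Collins, Huang, Tong and Xu overlapping with the
toric theorem of \cite{WZ26} is reported there. We have not seen it, and we claim
no priority in the toric case.

The other direction is better understood. Esparza and Zhang \cite{EZ26} proved
K-polystability, uniqueness and a Matsushima theorem for general shrinkers,
following \cite{CE25} for K-polystability in the asymptotically conical case. The
necessity of our condition should be seen as a combinatorial form of that
obstruction. We prove it directly, but the main content of Theorem~A is the
existence statement.

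Here is an outline of the argument. As in \cite{WZ26}, we compactify $X$, exhaust
$P$ by polytopes $P_k$, and solve for each $k$ a soliton equation whose right hand
side vanishes on the divisor at infinity. On a general spherical manifold there is
no real Monge-Ampère equation to work with. We use instead the convex function
\[
c_\varphi(\lambda)=\sup_X\left(\log|s_\lambda|^2-\varphi\right),
\]
where $s_\lambda$ is a highest weight section of weight $\lambda$. This is a
version of the Chebyshev transform of Witt Nyström \cite{WN14}. It allows us to run
the variational method, used for toric varieties in \cite{BB13} and for groups in
\cite{LTZ20}, with constants independent of $k$. The approximate solutions
$(\omega_k,f_k)$ are incomplete on $X$, so the usual gradient bound for shrinkers
is not available. We prove the following substitute.

\begin{propb}
There is a constant $m_0>0$ such that, for all large $k$,
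\[
f_k+m_0\geq1\quad\text{and}\quad
|\nabla f_k|^2_{\omega_k}\leq2m_0(f_k+m_0)\quad\text{on }X.
\]
\end{propb}

This estimate is used twice. It keeps the potentials from blowing up along the
flow of the soliton field, and it makes the limit metric complete. Neither step
depends on the shape of $P$ at infinity.

The criterion can be checked by hand in families of unbounded dimension. We do so
for some non-toric analogues of the surface of \cite{BCCD24}. Below, $Q^m$ is the
smooth quadric of dimension $m$, and $Q^{m-1}\subset Q^m$ is a hyperplane section.

\begin{thmc}
Let $m\geq2$.
\begin{enumerate}
\item For $1\leq d\leq m/2$, the blow-up of $\PP^m\times\C^d$ along
$Q^{m-1}\times\{0\}$ carries a shrinker.
\item The blow-up of $Q^m\times\C$ along $Q^{m-1}\times\{0\}$ carries an
$\mathrm{SO}(m+1)\times S^1$-invariant shrinker if and only if $m\leq3$.
\end{enumerate}
\end{thmc}

Section~\ref{sec_legendre} sets up the transform $c_\varphi$, and
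Section~\ref{sec_fibrations} the compactification and the polytopes $P_k$.
Section~\ref{sec_strategy} gives the plan of the construction together with some
analytic preliminaries. The approximate solutions are obtained in
Section~\ref{sec_ding}. Necessity is proved in Section~\ref{sec_obstruction}
(Proposition~\ref{prop_obstruction}). Section~\ref{sec_uniform} contains the proofs
of Proposition~B, of sufficiency (Theorem~\ref{thm_sufficient}) and of Theorem~C.

\section*{Notations}

For spherical varieties we refer to \cite{Tim11}. Fix a Borel subgroup
$B\subset G$ and a spherical homogeneous space $O=G/H$ of dimension $n$. Let $M$ be
the lattice of weights of rational $B$-eigenfunctions on $O$, and $N$ its dual. We
assume that their rank $r$ is positive, as otherwise $O$ is a flag manifold and is
Kähler-Einstein. A $B$-stable prime divisor $D$ in an embedding of $O$ defines an
element $v_D\in N$. If $D$ is not $G$-stable it is called a \emph{color}. The
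$G$-invariant valuations span the cone $\cV\subset N_\R$.

The group $A=(N_G(H)/H)^0$ is a torus. It acts on every embedding of $O$, commutes
with $G$, and its Lie algebra is the space of $G$-invariant vector fields. Let
$A_c$ be its maximal compact subgroup. Each $a\in\cV_0$ defines a real holomorphic
vector field $V_a$, the fields $JV_a$ form the Lie algebra of $A_c$, and the time
one flow $\tau_a$ of $V_a$ is normalized by
$\tau_a^*|g|^2=e^{\pr{a}{p}}|g|^2$ for every $B$-eigenfunction $g$ of weight
$p\in M$.

There is a $B$-eigensection $s_\kappa$ of the anticanonical bundle, of weight
$\kappa$, whose divisor on any smooth embedding is $\sum_Da_DD$. Here the sum is
over all $B$-stable prime divisors, $a_D\geq1$, and $a_D=1$ if $D$ is $G$-stable
\cite{Bri97,GH15}. This section is a wedge product of vector fields from
$\mathfrak{g}$, so it is $A$-invariant. We let $\Pi(\lambda)$ be the product of the
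$\pr{\alpha}{\lambda}$ over the positive roots $\alpha$ that are not orthogonal to
$\kappa+M_\R$.

Metrics on line bundles are written additively. A metric $\varphi$ on the
anticanonical bundle is thus the same thing as a volume form $e^{-\varphi}$, and a
section $s$ defines a singular metric $\log|s|^2$. We set
$\omega_\varphi=\ddb\varphi$, and call $\varphi$ \emph{positive} if it is smooth and
$\omega_\varphi$ is Kähler. The derivative
$V_a\varphi:=\frac{d}{dt}|_{t=0}\tau_{ta}^*\varphi$ is a function. For a Kähler form
$\omega$, the operator $\Delta=\tr_\omega\ddb$ is half the Riemannian Laplacian, and
$L_{\nabla u/2}\,\omega=\ddb u$.

\section{Legendre transform on a spherical manifold}
\label{sec_legendre}

In this section we attach a convex function to each $K$-invariant metric, and we
show how a few of its values control the integral of $e^{-\varphi}$.

\subsection{Polyhedra and moment maps}

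Let $Z$ be a smooth embedding of $O$, and $L=-K_Z+\sum e_DD$, where the $e_D$ are
rational and vanish unless $D$ is $G$-stable. Then $L$ is $G\times A$-linearized.
Metrics on $L$ restrict to metrics on $-K_O$, which is how we compare metrics on
different such bundles. The moment polyhedron of $L$ is
\[
P(Z,L)=\{\lambda\in\kappa+M_\R~;~
d_D(\lambda):=a_D+e_D+\pr{v_D}{\lambda-\kappa}\geq0\ \ \forall D\}.
\]

A $K$-invariant positive metric $\varphi$ on $L$ has a moment map
\[
\mathbf{m}_\varphi:Z\to(\mathfrak{g}/\mathfrak{k})^*\simeq\mathfrak{k}^*,\qquad
\pr{\mathbf{m}_\varphi}{\xi}=\tfrac12\tfrac{d}{dt}\big|_{t=0}\exp(-t\xi)^*\varphi.
\]
Let $\mu_\varphi(x)$ be the point where $K\cdot\mathbf{m}_\varphi(x)$ meets the
positive Weyl chamber. The following is classical.

\begin{thm}[\cite{Bri87,Bri89,HW90}]
\label{thm_moment}
If $Z$ is projective, then $\mu_\varphi$ maps $Z$ onto $P(Z,L)$, its fibers are
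the $K$-orbits, and it sends $\omega_\varphi^n$ to $C_O\Pi(\lambda)d\lambda$, where
$C_O>0$ depends only on $O$.
\end{thm}

Applying this to a $K\times A_c$-invariant metric, we see that $A_c$ preserves each
$K$-orbit in $O$. Hence $K$-invariant functions and metrics are $A_c$-invariant. In
particular $V_a=\frac12\nabla(V_a\varphi)$ for every $K$-invariant positive metric
$\varphi$, whether or not $Z$ is projective.

\subsection{The transform}

Choose $B$-eigenfunctions $g_1,\ldots,g_r$ whose weights $p_1,\ldots,p_r$ form a basis
of $M$. For $\lambda=\kappa+\sum x_ip_i$, set
\[
\ell_\lambda=\log|s_\kappa|^2+\sum_ix_i\log|g_i|^2,\qquad
\psi_\lambda=\sup_{\gamma\in K}\gamma^*\ell_\lambda.
\]
Then $\ell_\lambda$ is affine in $\lambda$, $\psi_\lambda$ is convex in $\lambda$, and
\begin{equation}
\label{eq_weight}
\tau_a^*\ell_\lambda=\ell_\lambda+\pr{a}{\lambda-\kappa},\qquad
\tau_a^*\psi_\lambda=\psi_\lambda+\pr{a}{\lambda-\kappa}.
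\end{equation}
Let $\theta$ be a smooth metric on $L$, and let $|\sigma_D|\leq1$ be a smooth norm of
the canonical section of $\mathcal{O}(D)$. We have
\begin{equation}
\label{eq_ell}
\ell_\lambda=\theta+\sum_Dd_D(\lambda)\log|\sigma_D|^2
+(\text{a smooth function, affine in }\lambda).
\end{equation}
In particular $\ell_\lambda$ is a psh metric on $L$ if $\lambda\in P(Z,L)$.

\begin{defn}
The \emph{transform} of a continuous $K$-invariant metric $\varphi$ on $L$ is the lower
semicontinuous convex function on $P(Z,L)$ given by
$c_\varphi(\lambda)=\sup_Z(\ell_\lambda-\varphi)$.
\end{defn}

By invariance and by \eqref{eq_weight},
\begin{equation}
\label{eq_young}
\varphi\geq\psi_\lambda-c_\varphi(\lambda),\qquad
c_{\tau_a^*\varphi}=c_\varphi-\pr{a}{\cdot-\kappa}.
\end{equation}
If $Z$ is projective, then $c_\varphi$ is bounded and
$|c_\varphi-c_{\varphi'}|\leq\sup|\varphi-\varphi'|$.

\begin{lem}
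\label{lem_legendre}
Let $\varphi$ be $K$-invariant and positive. Assume that $\mu_\varphi$ takes values in
$P(Z,L)$, that its fibers are $K$-orbits, and that $\ell_\lambda-\varphi$ has a maximum
for every $\lambda\in P(Z,L)$. All this holds if $Z$ is projective. Then for $x\in Z$ and
$\lambda=\mu_\varphi(x)$,
\[
\varphi(x)=\psi_\lambda(x)-c_\varphi(\lambda),\qquad
V_a\varphi(x)=\pr{a}{\lambda-\kappa}.
\]
In particular $\varphi=\sup_{\lambda\in P(Z,L)}(\psi_\lambda-c_\varphi(\lambda))$.
\end{lem}

\begin{proof}
Let $x'$ be a maximum point of $\ell_\lambda-\varphi$. By \eqref{eq_ell} this function is
smooth near $x'$. Its derivative along $\xi\in\mathfrak{b}$ vanishes there, and
$\exp(-t\xi)^*\ell_\lambda=\ell_\lambda+2t\operatorname{Re}\lambda(\xi)$. Hence
$\pr{\mathbf{m}_\varphi(x')}{\xi}=\operatorname{Re}\lambda(\xi)$. Since
$\mathfrak{g}=\mathfrak{k}+\mathfrak{b}$, this says that $\mathbf{m}_\varphi(x')=\lambda$,
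so $x'\in Kx$. The first equality holds at $x'$ by \eqref{eq_young} and the choice of
$x'$. The second holds at $x'$ by differentiating along $V_a$. Both are $K$-invariant.
\end{proof}

\subsection{An integrability criterion}
\label{sec_integrability}

Fix a smooth projective toroidal embedding $\widetilde{Z}$ of $O$. Its boundary is a
normal crossing divisor $\bigcup E_i$, and no color contains a $G$-orbit. The vectors
$v_i:=v_{E_i}$ generate the cone $\cV$, and those whose divisors pass through a given
point are linearly independent. Choose $K$-invariant norms, put
$t_i=-\log|\sigma_{E_i}|^2\geq0$, and let $e^{-\vartheta}$ be the product of
$e^{\sum t_i}$ with a smooth $K$-invariant volume form on $\widetilde{Z}$.

\begin{lem}
\label{lem_toroidal}
For $\lambda\in P(Z,L)$ we have, on $O$,
\[
-C_\lambda\leq\psi_\lambda-\vartheta+\sum_it_i\pr{v_i}{\lambda-\kappa}\leq C(1+|\lambda|).
\]
\end{lem}

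\begin{proof}
By \eqref{eq_ell} on $\widetilde{Z}$, the middle term at $x$ is
$\sup_{\gamma\in K}h_\lambda(\gamma x)$, where $h_\lambda$ is the sum of
$\sum_{D\text{ color}}d_D(\lambda)\log|\sigma_D|^2$ and a smooth function affine in
$\lambda$. The coefficients $d_D(\lambda)$ of the colors do not depend on the embedding, so
they are nonnegative. This gives the upper bound. A $K$-orbit is Zariski dense in its
$G$-orbit, so it is not contained in the union of the colors. The continuous function
$\sup_\gamma e^{h_\lambda(\gamma x)}$ is therefore positive on the compact manifold
$\widetilde{Z}$, which gives the lower bound.
\end{proof}

\begin{cor}
\label{cor_integrable}
Let $\Lambda\subset P(Z,L)$ be a finite set such that
$\min_{\lambda\in\Lambda}\pr{v}{\lambda-\kappa}<0$ for all $v\in\cV\setminus\{0\}$. Then
$\int_O\exp(-\max_{\lambda\in\Lambda}\psi_\lambda)<\infty$.
\end{cor}

\begin{proof}
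Near a point of $\widetilde{Z}$ lying on the $E_i$ with $i\in I$ and on no other, the
integrand is at most
\[
C\exp\Big(\min_{\lambda\in\Lambda}\Big\langle\sum_{i\in I}t_iv_i,\lambda-\kappa\Big\rangle\Big)
e^{-\vartheta}\leq C\exp\Big(-\epsilon\sum_{i\in I}t_i\Big)e^{-\vartheta}
\]
for some $\epsilon>0$, and $\prod_{i\in I}|\sigma_{E_i}|^{2\epsilon-2}$ is integrable.
\end{proof}

\section{Spherical Fano fibrations}
\label{sec_fibrations}

We now describe the manifolds of Theorems~A and~C, and approximate their polyhedra
by polytopes.

\subsection{Definition and examples}

From now on $X$ is a smooth embedding of $O$, projective over an affine variety, with
$-K_X$ ample. We set $P=P(X,-K_X)$. The point $\kappa$ is interior to $P$, and $\Pi>0$ in
the interior of $P$. The recession cone of $P$ is generated by the highest weights of
$\C[X]$. An element of $\cV_0$ lies in $\cR$ if and only if it is positive on this cone
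minus the origin. In particular $\cR$ is open in $\cV_0$.

\begin{exa}
\label{exa_blowup}
Let $m\geq2$, let $Y$ be $\PP^m$ or $Q^m$, and let $D=Q^{m-1}\subset Y$. Then
$-K_Y\sim_{\mathbb{Q}}\iota D$, with $\iota=(m+1)/2$ or $\iota=m$ respectively. For
$1\leq d<\iota$, let $X$ be the blow-up of $Y\times\C^d$ along $D\times\{0\}$, with
exceptional divisor $E$. The divisor $D-E$ is globally generated and relatively ample over
$Y\times\C^d$, so $-K_X=(\iota-d)D+d(D-E)$ is ample. This Fano fibration is spherical under
$\mathrm{SO}_{m+1}(\C)\times\mathrm{GL}_d(\C)$.

A simple summand of $H^0(X,-lK_X)$ consists of the products of $\sigma_D^{lx}$ with the
harmonic polynomials of the appropriate degree on $\C^{m+1}$ and with the forms of degree
$ly$ on $\C^d$. In the coordinates $(x,y)$ we get, up to a constant factor in $\Pi$,
\[
P=\{0\leq x\leq\iota,\ y\geq0,\ x+y\geq d\},\quad
\Pi=(\iota-x)^{m-1}y^{d-1},\quad\kappa=(1,d).
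\]
The valuation cone is $\R_{\geq0}\times\R$. Hence $\Xi=\R_{<0}\times\{0\}$ and
$\cR=\{0\}\times\R_{>0}$.
\end{exa}

\subsection{Compactification}
\label{sec_compactification}

Choose nonconstant simple submodules of $\C[X]$ that generate it as an algebra.
Orthonormal bases of these define a proper map $z:X\to\C^q$ with $|z|$ invariant under
$K$. Set $\chi=\log(1+|z|^2)$. For $b\in\cR$ the coordinates of $z$ have positive weights,
so there is $\epsilon_0>0$ such that
\begin{equation}
\label{eq_expanding}
V_b|z|^2\geq\epsilon_0|z|^2.
\end{equation}

Together with sections of a multiple of $-K_X$, the map $z$ embeds $X$ equivariantly as a
closed subvariety of some $\C^q\times\PP^{q'}$. Let $\Xb$ be a $G\times A$-equivariant
resolution of its closure in $\PP^q\times\PP^{q'}$ which is an isomorphism over $X$. The
hyperplane at infinity of $\PP^q$ pulls back to an effective divisor $D_\infty$ with support
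$\Xb\setminus X$. Subtract a small exceptional divisor from the pullback of
$\mathcal{O}(1,1)$, rescale, and add a large multiple of $D_\infty$. This gives an ample
$\mathbb{Q}$-divisor
\[
L_0=-K_{\Xb}+\sum_{D\subset\Xb\setminus X}e_DD,\qquad e_D\geq0.
\]
Fix a $K$-invariant positive metric $\theta_0$ on $L_0$, and for $k\in\mathbb{N}$ put
\[
L_k=L_0+kD_\infty,\quad\theta_k=\theta_0+k\chi,\quad
\eta_k=\ddb\theta_k,\quad P_k=P(\Xb,L_k).
\]
Let $\cH_k$ be the set of $K$-invariant positive metrics on $L_k$. It contains $\theta_k$,
and
\begin{equation}
\label{eq_degenerate}
e^{-\theta_k}=\exp\Big(\sum_{D\subset\Xb\setminus X}e_{D,k}\log|\sigma_D|^2
+\text{smooth}\Big)\eta_k^n,\qquad e_{D,k}\geq0.
\end{equation}
If $X$ is compact we simply take $\Xb=X$, $\chi=0$ and $L_k=-K_X$.

The polytopes $P_k\subset P$ increase with $k$ and contain $\kappa$ in their interior. Each
$\lambda\in P$ lies in $P_j$ for some $1\leq j\leq C(1+|\lambda|)$. For $\theta=\theta_j$, the
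smooth term in \eqref{eq_ell} is affine in $(\lambda,j)$, so
\begin{equation}
\label{eq_psi_global}
\psi_\lambda\leq\theta_j+C(1+|\lambda|+j)\qquad\text{for }\lambda\in P_j.
\end{equation}
It follows that on each compact set $S\subset X$,
\begin{equation}
\label{eq_psi_local}
\psi_\lambda\leq\theta_0+C_S(1+|\lambda|)\qquad\text{for }\lambda\in P.
\end{equation}

\subsection{Barycenters}

\begin{lem}
\label{lem_barycenter}
Assume $\cR\neq\emptyset$. There is exactly one $b\in\cR$ with
$\bary_b(P)\in\kappa+\cV_0^\perp$, namely the minimizer of
$W(b)=\int_Pe^{-\pr{b}{\lambda-\kappa}}\Pi\,d\lambda$. For large $k$ there are $b_k\in\cR$
such that $\bary_{b_k}(P_k)\in\kappa+\cV_0^\perp$, $b_k\to b$ and
$\bary_{b_k}(P_k)\to\bary_b(P)$.
\end{lem}

\begin{proof}
The condition says that $b$ is a critical point of the strictly convex function $W$. As
$\kappa$ is interior to $P$, $W$ tends to infinity with $|b|$. A boundary point of $\cR$
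vanishes on some recession direction of $P$, along which $\Pi$ is nondecreasing, so the
integral diverges at such a point. By Fatou's lemma $W$ is proper on $\cR$, which proves the
first claim. The corresponding integrals over $P_k$ are convex and converge to $W$ locally
uniformly on $\cR$, so they have critical points $b_k\to b$. For large $k$,
\begin{equation}
\label{eq_reeb}
\pr{b_k}{\lambda-\kappa}\geq\epsilon|\lambda|-C\qquad\text{on }P,
\end{equation}
with $\epsilon>0$ and $C$ independent of $k$. The barycenters then converge by dominated
convergence.
\end{proof}

Since $\Xi$ is an open subset of $\cV_0^\perp$, this $b$ is the only candidate in Theorem~A.

\section{Strategy of proof}
\label{sec_strategy}

This section introduces the approximate equations, and collects the estimates for the
weighted Monge-Ampère operator that we will need.

\subsection{The approximate equations}

Let $\varphi$ be a $K$-invariant positive metric on $-K_X$, $V=V_b$ and $f=V\varphi$. Since
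$V=\nabla f/2$, the soliton equation holds as soon as $e^{-f}\omega_\varphi^n$ is a constant
multiple of $e^{-\varphi}$. Assuming that $\bary_b(P)\in\kappa+\Xi$, we will proceed in three
steps:
\begin{itemize}
\item find, for large $k$, a $C^1$ metric $\varphi_k$ on $L_k$, positive on $X$, such that
\begin{equation}
\label{eq_k}
e^{-f_k}\omega_k^n=\gamma_ke^{-\varphi_k}\quad\text{on }X,\qquad
\omega_k=\ddb\varphi_k,\quad f_k=V_{b_k}\varphi_k,\quad\gamma_k>0;
\end{equation}
\item bound $\varphi_k$ on compact subsets of $X$, independently of $k$;
\item show that the limit metric is complete.
\end{itemize}

\subsection{The drift Laplacian}

Let $\varphi$ be $K$-invariant and positive, on $X$ or on $\Xb$. Write $\omega=\omega_\varphi$,
$V=V_a$, $f=V\varphi$, and
\[
\cL=\Delta-V,\qquad\Ric_f=\Ric(\omega)+\ddb f.
\]
The operator $\cL$ is symmetric with respect to $e^{-f}\omega^n$, and $Vf=|\nabla f|^2/2$.

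\begin{lem}
\label{lem_drift}
Let $\eta$ be a Kähler form on $\Xb$. There is a constant $C$, depending only on $\eta$ and on
a bound for $|a|$, such that
\begin{equation}
\label{eq_yau}
\cL\log\tr_\eta\omega\geq-\frac{\tr_\eta\Ric_f}{\tr_\eta\omega}-C\tr_\omega\eta-C.
\end{equation}
If $e^{-f}\omega^n$ is a constant multiple of $e^{-\varphi}$, then $\Ric_f=\omega$,
$\cL f=-f$, and $\cL\log(Vf)\geq-1$ wherever $V\neq0$.
\end{lem}

\begin{proof}
The Aubin-Yau inequality, in the form given in \cite{Siu87}, is
\[
\Delta\log\tr_\eta\omega\geq-\frac{\tr_\eta\Ric(\omega)}{\tr_\eta\omega}-C\tr_\omega\eta.
\]
Since $L_V\omega=\ddb f$ and $L_V\eta$ is bounded, we have
$V\tr_\eta\omega\leq\tr_\eta\ddb f+C\tr_\eta\omega$. This proves \eqref{eq_yau}.

Under the last assumption, applying $\ddb\log$ and $L_V$ to the equation gives
$\Ric_f=\omega$ and $\cL f=-f$. Let $U$ be the holomorphic $(1,0)$-field with real part $V$,
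so that $Vf=|U|^2$. Viewing $(1,1)$-forms as hermitian forms, Bochner's inequality reads
$\Delta\log|U|^2\geq-\Ric(U,\overline{U})/|U|^2$. As $[V,U]=0$, we also have
$V|U|^2=(\ddb f)(U,\overline{U})$. The last claim follows.
\end{proof}

\subsection{The weighted Calabi problem}

We use two standard results. The first is Kołodziej's estimate \cite{Kol98}: on a compact
Kähler manifold $(\Xb,\eta)$, the oscillation of a Kähler potential $u$ is bounded in terms
of the $L^2$ norm of $(\eta+\ddb u)^n/\eta^n$. The second is the following form of the
Evans-Krylov estimate \cite{Wan12}. If a smooth psh function on a ball is bounded together
with its Laplacian, and its Monge-Ampère density is bounded away from zero and bounded in
$C^\alpha$, then it satisfies an interior $C^{2,\alpha'}$ bound for some $\alpha'>0$.

Fix $k$ and $V=V_{b_k}$. For $\varphi\in\cH_k$, let $\MA(\varphi)$ be the probability measure
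proportional to $e^{-V\varphi}\omega_\varphi^n$. Let $\nu_k$ be the probability measure on $P_k$
proportional to $e^{-\pr{b_k}{\lambda-\kappa}}\Pi\,d\lambda$. By Theorem~\ref{thm_moment} and
Lemma~\ref{lem_legendre}, the function $V\varphi$ is bounded independently of $\varphi$, and
\begin{equation}
\label{eq_mass}
\int e^{-V\varphi}\omega_\varphi^n=C_O\int_{P_k}e^{-\pr{b_k}{\lambda-\kappa}}\Pi\,d\lambda,
\qquad(\mu_\varphi)_*\MA(\varphi)=\nu_k.
\end{equation}
The next lemma goes back to Zhu \cite{Zhu00}. The Laplacian bound is the one of
\cite[Section~2]{WZ26}, which follows \cite{BBEGZ19}. We recall the proof.

\begin{lem}
\label{lem_calabi}
Let $e^F\eta_k^n$ be a smooth $K$-invariant probability measure on $\Xb$. There is
$\varphi=\theta_k+u\in\cH_k$ with $\sup u=0$ and $\MA(\varphi)=e^F\eta_k^n$. For fixed $k$:
\begin{enumerate}
\item $\sup|u|$ is bounded in terms of $\|e^F\|_{L^2}$;
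\item if $F=F^+-F^-$ with $\ddb F^\pm\geq-C_0\eta_k$, $F^+\leq C_0$ and
$|F^-|+|VF^-|\leq C_0$, then $\tr_{\eta_k}\omega_\varphi$ is bounded in terms of $C_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\eta=\eta_k$ and $\omega=\omega_\varphi$. Since $V\varphi$ is bounded, (1) is
Kołodziej's estimate. For (2), we have $\Ric_f=\Ric(\eta)-\ddb F$, and
$\tr_\eta\alpha\leq\tr_\eta\omega\cdot\tr_\omega\alpha$ for any $\alpha\geq0$. Apply this to
$\alpha=C\eta+\ddb F^-$ in \eqref{eq_yau}. As $Vu$ and $VF^-$ are bounded, we get for a large
constant $C_1$
\[
\cL(\log\tr_\eta\omega+F^--C_1u)\geq\tr_\omega\eta-C.
\]
At a maximum point of the function in parentheses, $\tr_\omega\eta$ is therefore bounded, and
so is $\tr_\eta\omega\leq n(\tr_\omega\eta)^{n-1}\omega^n/\eta^n$. Together with (1), this
proves (2).

For existence, use the continuity method with densities proportional to $e^{tF}$, among
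$K$-invariant potentials. The linearized operator is $\cL$, which is self-adjoint with kernel
the constants, so the set of good parameters is open. By (1) and (2) the solutions are bounded
in $C^{1,\alpha}$, so $V\varphi$ is bounded in $C^\alpha$. The Evans-Krylov and Schauder
estimates then show that this set is closed.
\end{proof}

\section{Estimates on the Ding functional}
\label{sec_ding}

In this section we assume that $\beta:=\bary_b(P)\in\kappa+\Xi$, and we solve \eqref{eq_k}.
Let $\beta_k$ be the barycenter of $\nu_k$. For a continuous $K$-invariant metric $\varphi$ on
$L_k$, set
\[
\cD_k(\varphi)=\int_{P_k}c_\varphi\,d\nu_k-\log\int_Xe^{-\varphi}.
\]

\subsection{Uniform coercivity}

Fix a scalar product on $M_\R$ and use it to identify $M_\R$ with $N_\R$. Since
$\beta_k-\kappa\in\cV_0^\perp$, \eqref{eq_young} shows that $\cD_k$ is unchanged when $\varphi$
is replaced with $\tau_a^*\varphi+C$. By such a change we can make $\varphi$ \emph{normalized},
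which means that $c_\varphi(\beta_k)=0$ and that $c_\varphi$ has at $\beta_k$ a subgradient
$a_\varphi$ orthogonal to $\cV_0$. In that case
\[
\widetilde{c}_\varphi:=c_\varphi-\pr{a_\varphi}{\cdot-\beta_k}\geq0,\qquad
I_\varphi:=\int\widetilde{c}_\varphi\,d\nu_k=\int c_\varphi\,d\nu_k.
\]

\begin{prop}
\label{prop_coercive}
There are $\epsilon,C>0$ such that, for all large $k$ and all normalized $\varphi$,
\[
\cD_k(\varphi)\geq\tfrac12I_\varphi+2\epsilon|a_\varphi|-C.
\]
Moreover $\inf_{\cH_k}\cD_k\leq C$.
\end{prop}

\begin{proof}
Choose $R>0$ such that the closed ball $B(\beta,3R)$ lies in the interior of $P$. For large $k$
the density of $\nu_k$ is uniformly bounded below on this ball. By the mean value inequality,
$\widetilde{c}_\varphi\leq C_1I_\varphi$ on $B(\beta,2R)\supset B(\beta_k,R)$. As
$\widetilde{c}_\varphi$ is convex and vanishes at $\beta_k$, there is $0<\delta\leq R/2$,
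independent of $k$ and $\varphi$, such that
\[
\widetilde{c}_\varphi\leq\tfrac12I_\varphi\quad\text{on }B(\beta_k,2\delta).
\]

Let $\Sigma$ consist of $\beta$ and the points $\beta\pm\delta e_i$, where $(e_i)$ is an
orthonormal basis of $\cV_0^\perp$. Decreasing $\delta$, we may assume
$\Sigma\subset\kappa+\Xi$. Put $\epsilon=\delta/(4\sqrt{r})$. For $p\in\Sigma$ let
$\Lambda_p=\{p\pm\epsilon e_i'\}$, where $(e_i')$ is an orthonormal basis of $M_\R$. Since
$\pr{v}{p-\kappa}\leq0$ for $v\in\cV$, Corollary~\ref{cor_integrable} applies to each of the
finitely many sets $\Lambda_p$. With \eqref{eq_young} this gives
\[
\log\int_Xe^{-\varphi}\leq\max_{\Lambda_p}c_\varphi+C\qquad\text{for all }p\in\Sigma.
\]
Take $k$ so large that $|\beta_k-\beta|\leq\epsilon$. Then
$\Lambda_p\subset B(\beta_k,2\delta)$. Since $a_\varphi\in\cV_0^\perp$, some $p\in\Sigma$
satisfies $\pr{a_\varphi}{p-\beta}\leq-4\epsilon|a_\varphi|$. For this $p$ we have
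$c_\varphi\leq\frac12I_\varphi-2\epsilon|a_\varphi|$ on $\Lambda_p$, and the first claim follows.

For the second, consider $\varphi=\theta_0+k\log(1+|z|^2/k)\in\cH_k$. On the one hand
$\varphi\leq\theta_0+|z|^2$, so $\int e^{-\varphi}$ is bounded below independently of $k$. On
the other hand $\varphi\geq\theta_j-j\log j$ for $1\leq j\leq k$. Apply \eqref{eq_psi_global}
with the least $j\geq1$ such that $\lambda\in P_j$. This gives
$c_\varphi(\lambda)\leq C(1+|\lambda|)^2$, and $\int c_\varphi\,d\nu_k\leq C$ by \eqref{eq_reeb}.
\end{proof}

\begin{cor}
\label{cor_bounds}
There are constants $C$ and $C_j$, $j\geq0$, with the following property. If $k$ is large,
$\varphi$ is normalized and $\cD_k(\varphi)\leq\inf_{\cH_k}\cD_k+1$, then
\begin{enumerate}
\item $\left|\log\int_Xe^{-\varphi}\right|\leq C$;
\item $c_\varphi(\lambda)\geq-C(1+|\lambda|)$ on $P_k$;
\item $\int_Xe^{-4(\varphi-\theta_j)}\eta_j^n\leq C_j$ for $0\leq j\leq k$.
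\end{enumerate}
\end{cor}

\begin{proof}
The proposition bounds $I_\varphi$, $|a_\varphi|$ and $|\cD_k(\varphi)|$, which gives (1) and
(2). For (3), let $p_i$ be the vertices of $P_j$, and let
$\lambda_i=(1-\delta)p_i+\delta\kappa$ with $0<\delta<1$. These points are interior to
$P_j\subset P_k$, so the mean value inequality gives $c_\varphi(\lambda_i)\leq C(j,\delta)$. By
Lemma~\ref{lem_toroidal},
\[
\psi_{\lambda_i}\geq(1-\delta)\psi_{p_i}+\delta\psi_\kappa-C(j,\delta).
\]
By Lemma~\ref{lem_legendre} for $\theta_j$ and the convexity of $\psi_\lambda$ in $\lambda$, we
have $\max_i\psi_{p_i}\geq\theta_j-C(j)$. Using \eqref{eq_young} we obtain
\[
\varphi-\theta_j\geq\delta(\ell_\kappa-\theta_j)-C(j,\delta).
\]
By \eqref{eq_ell}, $e^{-4\delta(\ell_\kappa-\theta_j)}$ is integrable on $\Xb$ when
$\delta=\delta(j)$ is small.
\end{proof}

\subsection{Existence of a minimizer}

To stay among smooth metrics, we regularize a minimizing sequence by three steps of an
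approximate Ricci iteration (compare \cite{Rub08,BBEGZ19}).

\begin{prop}
\label{prop_compact}
For large $k$, there is a normalized metric $\varphi_k$ on $L_k$ such that:
\begin{enumerate}
\item $\varphi_k$ is a $C^1$ limit of elements of $\cH_k$, and
$\cD_k(\varphi_k)=\inf_{\cH_k}\cD_k$;
\item on $X$, $\varphi_k$ is positive, solves \eqref{eq_k}, and $\tr_{\eta_0}\omega_k$ is
bounded by a constant depending on $k$;
\item $|\log\gamma_k|$ is bounded independently of $k$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\mathbf{p}_\varphi=e^{-\varphi}/\int e^{-\varphi}$, and for continuous metrics set
\[
\mathcal{J}(\varphi,\varphi')=\log\int e^{\varphi-\varphi'}\mathbf{p}_\varphi
-\int(\varphi-\varphi')\mathbf{p}_\varphi.
\]
By Jensen's inequality $\mathcal{J}\geq0$, with equality only if $\varphi-\varphi'$ is
constant. For $\varphi,\varphi'\in\cH_k$, \eqref{eq_young} and Lemma~\ref{lem_legendre} give
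$(c_\varphi-c_{\varphi'})\circ\mu_{\varphi'}\geq\varphi'-\varphi$. Integrating against
$\MA(\varphi')$ and using \eqref{eq_mass}, we find
\begin{equation}
\label{eq_monotone}
\cD_k(\varphi)-\cD_k(\varphi')\geq\mathcal{J}(\varphi,\varphi')
+\int(\varphi'-\varphi)\big(\MA(\varphi')-\mathbf{p}_\varphi\big).
\end{equation}

Take $K$-invariant norms in \eqref{eq_degenerate}, and let $F_\epsilon$ be the exponent there
with $|\sigma_D|^2$ replaced by $|\sigma_D|^2+\epsilon$. For $0<\epsilon\leq1$ we have
$F_\epsilon\leq C$ and $\ddb F_\epsilon\geq-C\eta_k$. Given $\varphi=\theta_k+u\in\cH_k$,
Lemma~\ref{lem_calabi} provides $\varphi^\epsilon\in\cH_k$ with
$\sup(\varphi^\epsilon-\theta_k)=0$ and $\MA(\varphi^\epsilon)$ proportional to
$e^{F_\epsilon-u}\eta_k^n$. As $\epsilon\to0$ with $\varphi$ fixed,
$\varphi^\epsilon-\theta_k$ stays bounded and the density of $\MA(\varphi^\epsilon)$ converges
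uniformly to that of $\mathbf{p}_\varphi$. So the last term of \eqref{eq_monotone}, for
$\varphi'=\varphi^\epsilon$, tends to zero.

Let $(\phi_i)$ be a minimizing sequence in $\cH_k$. If $\epsilon_i\to0$ fast enough, it follows
that $\phi_i'=\phi_i^{\epsilon_i}$ is again minimizing and that
$\mathcal{J}(\phi_i,\phi_i')\to0$. We call $(\phi_i')$ a successor of $(\phi_i)$.

Start from a normalized minimizing sequence. By Corollary~\ref{cor_bounds} with $j=k$ and
Lemma~\ref{lem_calabi}(1), its successor has uniformly bounded potentials. By
Lemma~\ref{lem_calabi}(2) with $F^-=u$, the second and third successors also have uniformly
bounded Laplacians. Denote them by $(\phi_i)$ and $(\phi_i')$. Along a subsequence they converge
in $C^{1,\alpha}(\Xb)$ to metrics $\phi$ and $\phi'$ with $\mathcal{J}(\phi,\phi')=0$, so
$\phi-\phi'$ is constant. On compact subsets of $X$, the densities of $\omega_{\phi_i'}^n$ are
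bounded away from zero and bounded in $C^\alpha$. By the Evans-Krylov estimate, $\phi'$ is
$C^{2,\alpha'}$ and strictly psh on $X$, and it solves \eqref{eq_k}. It is then smooth on $X$ by
Schauder theory.

We obtain $\varphi_k$ by normalizing $\phi'$, which preserves (1) and (2). Finally $\gamma_k$ is
the quotient of the mass in \eqref{eq_mass} by $\int e^{-\varphi_k}$, so (3) follows from
Corollary~\ref{cor_bounds}(1).
\end{proof}

\section{Obstruction}
\label{sec_obstruction}

Here we prove that the condition of Theorem~A is necessary. We first establish a weak
inequality for a whole class of metrics. We then show that the soliton cannot be an extremal
case, except in the directions of $\cV_0$.

\subsection{The soliton vector field}

\begin{lem}
\label{lem_gradient}
Let $\varphi$ be a $K$-invariant positive metric on $-K_X$, and $h$ a smooth $K$-invariant real
function with holomorphic gradient. Then $h-V_a\varphi$ is constant for some $a\in\cV_0$.
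\end{lem}

\begin{proof}
The field $\nabla h/2$ is holomorphic and $K$-invariant, hence $G$-invariant. It is therefore of
the form $V_a+JV_{a'}$, so $JV_{a'}=\frac12\nabla(h-V_a\varphi)$. The function $h-V_a\varphi$ is
$A_c$-invariant, so it is killed by its own gradient, and it is constant.
\end{proof}

Let $(\omega,f)$ be a shrinker on $X$ with $\omega$ invariant under $K$. After averaging, $f$ is
invariant too. It is proper and bounded below by \cite{CZ10}. The metric $\varphi$ defined by
$e^{-\varphi}=e^{-f}\omega^n$ has curvature $\omega$. By the lemma, after adding the same
constant to $f$ and $\varphi$, we have $f=V_b\varphi$ for some $b\in\cV_0$.

\begin{lem}
\label{lem_reeb}
The vector $b$ lies in $\cR$.
\end{lem}

\begin{proof}
The critical set of $f$ is the fixed locus of a subtorus of $A$. It has finitely many components
and $f$ is constant on each, so it is compact. Every backward orbit of $V_b=\nabla f/2$
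accumulates on it. Let $g\in\C[X]$ be a $B$-eigenfunction of weight $p$ with $\pr{b}{p}\leq0$.
Then $|g|$ does not decrease along backward orbits, so it attains its maximum over $X$. Hence
$g$ is constant and $p=0$.
\end{proof}

\subsection{An integral inequality}

Fix $b\in\cR$ and $V=V_b$. We say that a $K$-invariant positive metric $\varphi$ on $-K_X$ is
\emph{proper} if $f=V\varphi$ is proper and bounded below.

We will use the equivariant form of Moser's argument. Suppose that $\varphi+su$ is
$K$-invariant and positive for $s$ in an interval containing $0$. Let $\Phi_s$ be the flow of the
time dependent field $-\frac12\nabla^su$, where $\nabla^s$ is the gradient for
$\omega_{\varphi+su}$. Differentiating in $s$, one sees that wherever $\Phi_s$ is defined it is
$K$-equivariant and pulls $\omega_{\varphi+su}$, $\mathbf{m}_{\varphi+su}$ and $V(\varphi+su)$
back to $\omega_\varphi$, $\mathbf{m}_\varphi$ and $V\varphi$.

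\begin{lem}
\label{lem_proper}
If $\varphi$ is proper, the conclusions of Theorem~\ref{thm_moment} and Lemma~\ref{lem_legendre}
hold for $(X,-K_X,\varphi)$. The function $c_\varphi$ is finite on $P$, and
$c_\varphi(\lambda)/|\lambda|\to+\infty$ as $|\lambda|\to\infty$.
\end{lem}

\begin{proof}
Fix $R\in\R$. By \eqref{eq_expanding}, for large $k$ we have $V\theta_k\geq R+1$ where
$|z|\geq1$. We may also assume that $P$ and $P_k$ coincide on $\{\pr{b}{\cdot-\kappa}\leq R\}$.
For $0\leq s\leq1$, the sets $\{(1-s)f+sV\theta_k\leq R\}$ lie in a fixed compact subset of $X$.
So Moser's flow for $u=\theta_k-\varphi$ maps $\{f<R\}$ diffeomorphically onto
$\{V\theta_k<R\}\subset\Xb$. As $R$ is arbitrary, the conclusions of Theorem~\ref{thm_moment}
pass from the $\theta_k$ to $\varphi$.

For each $j$, the function $V(\varphi-\theta_j)$ is nonnegative outside some compact set
$\{|z|\leq R_j\}$, which every backward orbit enters by \eqref{eq_expanding}. Hence
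$\varphi-\theta_j$ is bounded below. For $\lambda\in P_j$ this gives
$\ell_\lambda-\varphi\leq C+\theta_j-\theta_{j+1}=C-\chi$. So $\ell_\lambda-\varphi$ has a maximum,
and Lemma~\ref{lem_legendre} applies.

Finally, fix $x$ in the open $B$-orbit. By \eqref{eq_young}, for every $t>0$,
\[
c_\varphi(\lambda)\geq t\pr{b}{\lambda-\kappa}+(\ell_\lambda-\tau_{tb}^*\varphi)(x)
\geq t\pr{b}{\lambda-\kappa}-C|\lambda|-C_t,
\]
with $C$ independent of $t$. This proves the last claim.
\end{proof}

\begin{prop}
\label{prop_inequality}
Let $\varphi$ be proper, with $\int_Xe^{\epsilon f}e^{-\varphi}<\infty$ for some $\epsilon>0$. Let
$v=v_i$ be one of the generators of $\cV$ from Section~\ref{sec_integrability}, and set
$h=\pr{v}{\mu_\varphi-\kappa}$. Then $\int_Xh\,e^{-\varphi}\leq0$.
\end{prop}

\begin{proof}
For $t\in\R$, put
\[
\varphi_t=\sup_{\lambda\in P}\big(\psi_\lambda-c_\varphi(\lambda)+t\pr{v}{\lambda-\kappa}\big),
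\qquad I(t)=\int_Xe^{-\varphi_t}.
\]
By Lemma~\ref{lem_proper}, $\varphi_0=\varphi$ and $\varphi_t\geq\varphi+th$. By
\eqref{eq_psi_local} and the growth of $c_\varphi$, the supremum can be restricted, locally in
$(x,t)$, to a compact subset of $P$. So $\varphi_t$ is locally bounded, upper semicontinuous,
continuous in $t$, and $\varphi_{\operatorname{Re}\zeta}$ is psh on $X\times\C$.
Corollary~\ref{cor_integrable}, applied to the vertices of a small simplex around $\kappa$, shows
that $I$ is finite and continuous.

\emph{The function $\log I$ is concave.} This is an instance of Berndtsson's complex Prékopa
theorem \cite{Ber06}. We derive it from the Ohsawa-Takegoshi theorem with optimal constant on
Stein manifolds, by the method of \cite{GZ15}. Let $\mathbb{D}\subset\C$ be a disc with center
$\zeta_0$, and $d\zeta$ its normalized area measure. The open $B$-orbit $O_B$ is affine and
$s_\kappa$ trivializes its anticanonical bundle. By \cite{GZ15} there is a holomorphic function
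$g$ on $O_B\times\mathbb{D}$ with $g(\cdot,\zeta_0)=1$ and
\[
\int_{\mathbb{D}}\int_{O_B}|g|^2e^{-\varphi_{\operatorname{Re}\zeta}}\,d\zeta
\leq I(\operatorname{Re}\zeta_0).
\]
Being locally square integrable on $X\times\mathbb{D}$, $g$ extends holomorphically there.
Averaging over $A_c$ does not increase the integral, so we may assume that $g$ is $A$-invariant.
By \eqref{eq_expanding}, $g(\cdot,\zeta)$ then takes all its values on the compact set
$\{|z|\leq1\}$, so $g$ depends on $\zeta$ only. By Jensen's inequality and the subharmonicity of
$\log|g|$,
\[
\log I(\operatorname{Re}\zeta_0)
\geq\int_{\mathbb{D}}\big(\log|g|^2+\log I(\operatorname{Re}\zeta)\big)d\zeta
\geq\int_{\mathbb{D}}\log I(\operatorname{Re}\zeta)\,d\zeta.
\]
Thus $\log I(\operatorname{Re}\zeta)$ is superharmonic, as required.

\emph{The function $\log I$ is bounded below as $t\to+\infty$.} In a small neighborhood of a
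general point of $E_i\subset\widetilde{Z}$, consider the shell $\{t\leq t_i\leq t+1\}$. On this
shell, Lemma~\ref{lem_toroidal} gives
\[
\varphi_t\leq\vartheta+\sup_{\lambda\in P}\big(C(1+|\lambda|)-c_\varphi(\lambda)\big)
\leq\vartheta+C'.
\]
For large $t$, the volume of the shell with respect to $e^{-\vartheta}$ is bounded below by a
positive constant.

These two facts imply that $I$ is nondecreasing. Therefore
$\int e^{-\varphi}\leq I(t)\leq\int e^{-th}e^{-\varphi}$ for $t\geq0$. Since
$|h|\leq C(1+|f|)$, we can differentiate at $t=0$, which gives the result.
\end{proof}

\subsection{Obstruction to the existence of a shrinker}

\begin{prop}
\label{prop_obstruction}
If $X$ carries a $K$-invariant shrinker, then its soliton field $\nabla f/2$, for an invariant
potential $f$, is $V_b$ for some $b\in\cR$, and $\bary_b(P)\in\kappa+\Xi$.
\end{prop}

\begin{proof}
Let $\varphi$, $f$ and $b$ be as in Lemma~\ref{lem_reeb}. Then $\varphi$ is proper, and by
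Lemma~\ref{lem_proper} the map $\mu_\varphi$ sends $e^{-\varphi}=e^{-f}\omega^n$ to
$C_Oe^{-\pr{b}{\lambda-\kappa}}\Pi\,d\lambda$. So Proposition~\ref{prop_inequality} applies and
gives $\pr{v_i}{\bary_b(P)-\kappa}\leq0$ for all $i$. As the $v_i$ generate $\cV$, it remains to
prove that equality forces $v_i\in\cV_0$.

Assume that $h=\pr{v_i}{\mu_\varphi-\kappa}$ satisfies $\int he^{-\varphi}=0$. Let $u$ be smooth,
$K$-invariant and compactly supported. For small $|s|$, Proposition~\ref{prop_inequality} applies
to $\varphi+su$. Pulling back by Moser's flow, we get
\[
\int_Xh\,\Phi_s^*(e^{-\varphi-su})\leq0,
\]
with equality at $s=0$. The derivative at $s=0$ must vanish, that is,
$\int h(\cL u+u)e^{-\varphi}=0$. By averaging over $K$, this holds for all test functions. By
elliptic regularity $h$ is smooth and $\cL h=-h$.

We conclude by Futaki's argument \cite{Fut88}. Take adjoints with respect to $e^{-f}\omega^n$,
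and let $\alpha=\overline{\partial}h$. Since $JV_bh=0$, we have
$\overline{\partial}^*\alpha=-\cL h=h$. So $\alpha$ is an eigenform of the
$\overline{\partial}$-Laplacian with eigenvalue one. By the Bochner-Kodaira formula and
$\Ric_f=\omega$, this Laplacian equals $(\nabla^{0,1})^*\nabla^{0,1}+1$ on $(0,1)$-forms. Hence
$(\nabla^{0,1})^*\nabla^{0,1}\alpha=0$. By completeness there are compactly supported cutoff
functions $\varrho$ increasing to $1$ with $\sup|\nabla\varrho|\to0$. Integration by parts gives,
for the weighted $L^2$ norms,
\[
\|\varrho\alpha\|\leq C(1+\sup|\nabla\varrho|)\|h\|,\qquad
\|\varrho\nabla^{0,1}\alpha\|\leq C\sup|\nabla\varrho|\,\|\alpha\|.
\]
As $\|h\|<\infty$, we obtain $\nabla^{0,1}\alpha=0$, so $\nabla h$ is holomorphic. By
Lemmas~\ref{lem_gradient} and~\ref{lem_proper}, there is $a\in\cV_0$ such that
$\pr{v_i-a}{\cdot-\kappa}$ is constant on $P$. Thus $v_i=a$.
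\end{proof}

\section{Estimates independent of $k$}
\label{sec_uniform}

We return to the assumption $\bary_b(P)\in\kappa+\Xi$ and to the metrics $\varphi_k$ of
Proposition~\ref{prop_compact}. If $X$ is compact, they are already solitons. We therefore assume
that $X$ is not compact. Unless otherwise stated, constants do not depend on $k$.

\subsection{Proof of Proposition~B}

By Lemma~\ref{lem_legendre} and Proposition~\ref{prop_compact}(1), $f_k$ takes its values in the
interval $\pr{b_k}{P_k-\kappa}$. So each $f_k$ is bounded, and by \eqref{eq_reeb} there is $m_0>0$
such that $f_k+m_0\geq1$ for all large $k$.

Fix $k\geq1$, and write $f=f_k$, $V=V_{b_k}$ and $Q=Vf/(f+m_0)$. We must show that $Q\leq m_0$.
The function $Q$ is bounded, because $V$ extends to $\Xb$ and $\tr_{\eta_0}\omega_k$ is bounded.
Where $Q>0$, Lemma~\ref{lem_drift} gives
\[
\cL\log Q\geq-1+\frac{f}{f+m_0}+\frac{Vf}{(f+m_0)^2}=\frac{Q-m_0}{f+m_0}.
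\]
The function $w_k=\varphi_k-\theta_0$ differs from $k\chi$ by a bounded function, so it tends to
$+\infty$ at infinity. It satisfies
\begin{equation}
\label{eq_Lw}
\cL w_k=n-\tr_{\omega_k}\eta_0-f_k+V_{b_k}\theta_0\leq C.
\end{equation}
For $\delta>0$, the function $\log Q-\delta w_k$ has a maximum point in $X$. At that point
$Q\leq m_0+C\delta\sup(f+m_0)$. Hence, for every $x\in X$,
\[
Q(x)\leq\big(m_0+C\delta\sup(f+m_0)\big)e^{\delta(w_k(x)-\inf w_k)}.
\]
Letting $\delta\to0$ with $k$ fixed proves the proposition. \qed

\subsection{Estimates on the potentials}

\begin{lem}
\label{lem_lower}
For each $j\geq0$ there is $C_j$ such that $\varphi_k\geq\theta_j-C_j$ for all large $k>j$.
\end{lem}

\begin{proof}
The function $w=\varphi_k-\theta_j$ tends to $+\infty$ at infinity, so $e^{-w}$ is continuous on
$\Xb$. Choose a smooth $K$-invariant function $F$ on $\Xb$ with
\[
\max(1,e^{-2w})\leq e^F\leq2+e^{-2w}.
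\]
By Corollary~\ref{cor_bounds}(3), $\|e^F\|_{L^2}\leq C_j$. By the theorem of Aubin and Yau
\cite{Yau78}, the equation
\[
(\eta_j+\ddb u)^n=e^{u+F}\eta_j^n
\]
has a unique smooth Kähler solution, and $\theta_j+u\in\cH_j$. The maximum principle gives
$u\leq0$, so Kołodziej's estimate bounds the oscillation of $u$. Integrating the equation bounds
$\sup u$ from below. Thus $u\geq-C_j$.

Let $x\in X$ be a maximum point of $u-w$. Since $d(u-w)=0$ at $x$, Lemma~\ref{lem_legendre} gives
\[
f_k(x)=V_{b_k}(\theta_j+u)(x)\in\pr{b_k}{P_j-\kappa},
\]
so $f_k(x)\leq C_j$. We also have $\eta_j+\ddb u\leq\omega_k$ at $x$. By \eqref{eq_k} and
\eqref{eq_degenerate}, at this point
\[
e^{u-2w}\eta_j^n\leq\omega_k^n=\gamma_ke^{f_k-w}e^{-\theta_j}\leq C_je^{-w}\eta_j^n.
\]
Therefore $u-w\leq C_j$ at $x$, hence everywhere, and $w$ is bounded below as claimed.
\end{proof}

\begin{lem}
\label{lem_upper}
On each compact set $S\subset X$, the functions $w_k=\varphi_k-\theta_0$ and $f_k$ are uniformly
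bounded.
\end{lem}

\begin{proof}
Lower bounds are already known. For $x\in S$, let
$g(t)=(\tau_{tb_k}^*\varphi_k-\theta_0)(x)$. Then $g'(t)=f_k(\tau_{tb_k}x)$, and Proposition~B
reads
\begin{equation}
\label{eq_ode}
0\leq g''\leq m_0(g'+m_0).
\end{equation}
Lemma~\ref{lem_lower} with $j=0$ gives $g(t)\geq-C(1+|t|)$. The identity
$\varphi=\sup_{\lambda\in P_k}(\psi_\lambda-c_\varphi(\lambda))$ is stable under uniform limits, so it
holds for $\varphi_k$. By \eqref{eq_weight}, \eqref{eq_psi_local} and Corollary~\ref{cor_bounds}(2),
\[
g(t)\leq\sup_{\lambda\in P}\big(C_S(1+|\lambda|)+t\pr{b_k}{\lambda-\kappa}\big).
\]
By \eqref{eq_reeb}, there is $t_0>0$, depending only on $S$, such that $g(-t_0)$ is uniformly
bounded above. By convexity, so is $g'(-t_0-1)\leq g(-t_0)-g(-t_0-1)$. Integrating \eqref{eq_ode}
bounds $g'$ on $[-t_0-1,0]$. This bounds $g'(0)=f_k(x)$ and $g(0)=w_k(x)$.
\end{proof}

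\begin{lem}
\label{lem_laplacian}
There are constants $C$ and $C_1$ such that $\tr_{\eta_0}\omega_k\leq Ce^{C_1w_k}$ on $X$.
\end{lem}

\begin{proof}
We have $\Ric_{f_k}=\omega_k$ on $X$. By \eqref{eq_yau} and \eqref{eq_Lw}, for $C_1$ large enough,
\[
\cL(\log\tr_{\eta_0}\omega_k-C_1w_k)\geq\tr_{\omega_k}\eta_0+C_1f_k-C.
\]
The function in parentheses tends to $-\infty$ at infinity, by
Proposition~\ref{prop_compact}(2), so it has a maximum point in $X$. Since $f_k\geq-m_0$, both
$\tr_{\omega_k}\eta_0$ and $f_k$ are bounded above at that point. There, using $w_k\geq-C$ and
\eqref{eq_degenerate},
\[
\tr_{\eta_0}\omega_k\leq n(\tr_{\omega_k}\eta_0)^{n-1}\gamma_ke^{f_k-w_k}
\frac{e^{-\theta_0}}{\eta_0^n}\leq C.
\]
The maximum value is therefore uniformly bounded above.
\end{proof}

\subsection{Sufficient condition}

\begin{thm}
\label{thm_sufficient}
If $b\in\cR$ and $\bary_b(P)\in\kappa+\Xi$, then $X$ carries a $K$-invariant shrinker with soliton
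field $V_b$.
\end{thm}

\begin{proof}
The compact case is Proposition~\ref{prop_compact}. Otherwise, Lemmas~\ref{lem_upper}
and~\ref{lem_laplacian} bound $w_k$ and its Laplacian on compact subsets of $X$. So $w_k$ is locally
bounded in $C^{1,\alpha}$, and $f_k$ in $C^\alpha$. The Evans-Krylov and Schauder estimates apply to
\eqref{eq_k}. A subsequence of $(\varphi_k)$ thus converges in $C^\infty_{\mathrm{loc}}(X)$ to a
$K$-invariant positive metric $\varphi$. With $f=V_b\varphi$, $w=\varphi-\theta_0$ and some
$\gamma>0$, it satisfies
\[
e^{-f}\omega_\varphi^n=\gamma e^{-\varphi},\qquad f+m_0\geq1,\qquad|\nabla f|^2\leq2m_0(f+m_0),
\]
and $w\geq j\chi-C_j$ for every $j$. Only completeness remains to be proved.

We first show that $f$ is proper. Let $x\in X$ with $|z(x)|>1$. By \eqref{eq_expanding}, the
backward orbit of $x$ reaches the compact set $\{|z|=1\}$ within time $\chi(x)/\epsilon_0$. As $f$ is
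nondecreasing along the flow, on this piece of orbit we have $V_bw\leq f(x)+C_1$, where
$C_1=m_0+\sup|V_b\theta_0|$. Integrating, we get
\[
j\chi(x)-C_j\leq w(x)\leq C+(f(x)+C_1)\frac{\chi(x)}{\epsilon_0}.
\]
So the lower limit of $f$ at infinity is at least $j\epsilon_0-C_1$ for every $j$, and $f$ is proper.

The function $\sqrt{f+m_0}$ is then proper and has bounded gradient. Hence closed bounded sets are
compact, and $\omega_\varphi$ is complete.
\end{proof}

Theorem~A follows from this result, Proposition~\ref{prop_obstruction} and
Lemma~\ref{lem_barycenter}.

\subsection{Proof of Theorem~C}

We use the data of Example~\ref{exa_blowup} and identify $\cR$ with $\R_{>0}$. A bar denotes the
average over $P$ for the density $g=(\iota-x)^{m-1}y^{d-1}e^{-by}$. Let $b$ be the parameter given by
Lemma~\ref{lem_barycenter}, so that $\overline{y}=d$. By Theorem~A, an invariant shrinker exists if and
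only if $\overline{x}<1$.

\emph{The case $Y=\PP^m$.} The vector field $\xi=x\partial_x+(y-d)\partial_y$ is tangent to the edges
$x=0$ and $x+y=d$. It points outwards along the edge $y=0$, and $g$ vanishes on the edge $x=\iota$.
Hence $\int_P\operatorname{div}(g\xi)\geq0$, where
\[
\frac{\operatorname{div}(g\xi)}{g}=2-\frac{(m-1)x}{\iota-x}+(d-1)\Big(1-\frac{d}{y}\Big)-b(y-d).
\]
The last term has average zero, and the third has nonpositive average by Jensen's inequality. As
$x/(\iota-x)$ is strictly convex, we obtain $(m-1)\overline{x}/(\iota-\overline{x})<2$. This means that
$\overline{x}<2\iota/(m+1)=1$. The condition $d<\iota$ is the same as $d\leq m/2$, so (1) is proved.

\emph{The case $Y=Q^m$ and $d=1$.} Put $s=1-x$ and $p(s)=\big(1+\frac{s}{m-1}\big)^{m-1}$, and let
\[
\alpha_i=\int_0^1s^ip(s)e^{-bs}ds,\qquad\delta_i=\int_{1-m}^0|s|^ip(s)\,ds.
\]
Then $\delta_0=\frac{m-1}{m}$ and $\delta_1=\frac{(m-1)^2}{m(m+1)}$. Integrating first in $y$, the
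equation $\overline{y}=1$ becomes
\begin{equation}
\label{eq_example}
1-\frac1b=\frac{\alpha_1}{\alpha_0+\delta_0},
\end{equation}
and the condition $\overline{x}<1$ becomes $\alpha_1>\delta_1$. By \eqref{eq_example} we have $b>1$, so
$p(s)e^{-bs}$ decreases from the value $1$ on $[0,1]$. Hence $2\alpha_1\leq\alpha_0\leq1$, and then
$b<2$.
\begin{itemize}
\item If $m=2$, then
$\alpha_1\geq\int_0^1s(1+s)e^{-2s}ds=\frac12-2e^{-2}>\frac16=\delta_1$.
\item If $m=3$, suppose that $\alpha_1\leq\delta_1=\frac13$. Then \eqref{eq_example} gives
$1-1/b\leq\alpha_1/(2\alpha_1+\frac23)\leq\frac14$, so $b\leq\frac43$. As $\log p$ is concave and
$\log\frac32>\frac25$, we have $p(s)\geq e^{4s/5}$ on $[0,1]$. By Jensen's inequality,
\[
\alpha_1\geq\int_0^1se^{-8s/15}ds\geq\tfrac12e^{-16/45}>\tfrac13,
\]
a contradiction.
\item If $m=4$, suppose that $\alpha_1>\delta_1=\frac9{20}$. Then $1-1/b>\frac9{35}$, so $b>\frac43$.
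Since $p(s)\leq e^s$,
\[
\alpha_1\leq\int_0^1se^{-s/3}ds\leq\tfrac12-\tfrac19+\tfrac1{72}<\tfrac9{20},
\]
a contradiction.
\item If $m\geq5$, then $\alpha_1\leq\frac12<\frac8{15}\leq\delta_1$.
\end{itemize}
Thus $\alpha_1>\delta_1$ exactly when $m\leq3$, which proves (2). \qed

\end{document}
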